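# Drinfeld modular curves and zero-cycles over global function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Beilinson's conjectures predict that the Albanese kernel of a smooth projective variety over a global field is torsion. We prove this over every global function field for the varieties defined over a finite field whose points can be joined by chains of elliptic curves, and for all Calabi–Yau double covers of projective space defined over a finite field of odd characteristic. There is no restriction on the dimension. For varieties defined over a finite field we also show that the conjecture passes from the base to the total space of a fibration in elliptic curves, K3 surfaces or such double covers.

*2020 Mathematics Subject Classification.* 14C25 (primary), 11G09, 11G05 (secondary).

## 1. Introduction

**Motivation 1.1.** Beilinson's conjectures over a global field make two kinds of predictions: there are enough motivic classes to account for special values of $L$-functions, and the classes which no regulator detects are torsion. Pál [21] obtained a result of the first kind for elliptic curves over $\mathbb F_q(T)$ from their parametrization by Drinfeld modular curves. Here the same parametrization is used for a prediction of the second kind: a zero-cycle of degree zero with trivial image in the Albanese variety is torsion [3].

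We consider constant varieties, that is, varieties defined over a finite field and regarded over a global function field. The cases we know of in the literature come from two sources. Either the zero-cycles are supported on a curve over every field, or they are controlled by the motive of an abelian variety, and a weight argument of Soulé applies ([22]; see also Corollary 1 of [17]). For some non-constant cases see [6]. In characteristic zero the corresponding statement over fields of transcendence degree one fails for every surface with $p_g>0$ [15].

Our observation is that, for this question, non-constant elliptic curves are as good as rational curves. The conjecture can therefore be approached through chains of curves, with no information on the motive of the variety.

**Notation 1.2.** Let $k$ be an algebraic closure of $\mathbb F_p$ and let $\Omega$ be an algebraic closure of the rational function field $k(\theta)$. Every global field of characteristic $p$ embeds in $\Omega$. Varieties are irreducible. For a smooth projective variety $X$ over $k$ let $A_0(X)\subset CH_0(X_\Omega)\otimes\mathbb Q$ be the subspace of classes of degree zero, and put
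$$T(X)=\ker\big(A_0(X)\to \operatorname{Alb}_X(\Omega)\otimes\mathbb Q\big).$$
We say that $X$ *satisfies Beilinson's conjecture* if $T(X)=0$. The Albanese map is injective on torsion, by Roitman's theorem as completed by Milne [20]. So this condition says that the degree zero part of $CH_0(X_\Omega)$ is isomorphic to $\operatorname{Alb}_X(\Omega)$ under the Albanese map.

**Theorem 1.3.** *Let $X$ be a projective variety over $k$, let $E$ be an elliptic curve over $\Omega$ with $j(E)\notin k$, and let $g:E\to X_\Omega$ be a morphism. Then the points $g(P)$, $P\in E(\Omega)$, all have the same class in $CH_0(X_\Omega)$.*

**Definition 1.4.** Let $L\supseteq k$ be an algebraically closed field. A smooth projective curve over $L$ is *elementary* if it has genus one or is the base change of a curve over $k$. A non-empty proper $L$-scheme $W$ *has elementary zero-cycles* if the following holds for every algebraically closed $L'\supseteq L$: the degree zero part of $CH_0(W_{L'})\otimes\mathbb Q$ is spanned by the classes
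$$[g(P)]-[g(Q)],$$
where $D$ is an elementary curve over $L'$, $g:D\to W_{L'}$ is a morphism and $P,Q\in D(L')$.

The following is our main result.

**Theorem 1.5.** *Let $\pi:X\to Y$ be a surjective morphism of smooth projective varieties over $k$ whose geometric generic fiber has elementary zero-cycles. Then $\pi_*:T(X)\to T(Y)$ is an isomorphism. In particular every smooth projective variety over $k$ with elementary zero-cycles satisfies Beilinson's conjecture.*

**Proposition 1.6.** *Over any algebraically closed $L\supseteq k$ the following have elementary zero-cycles:*

*(i) projective varieties on which, over every algebraically closed extension of $L$, any two points are joined by a chain of curves of geometric genus at most one;*

*(ii) K3 surfaces;*

*(iii) the cyclic covers $w^N=f(x_0,\dots,x_n)$ of $\mathbb P^n$, where $N\ge2$, $f$ is a non-zero form of degree $Nm\geq3$, and $(N-1)m\le n+1$;*

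*(iv) products of schemes with elementary zero-cycles, and their images under surjective morphisms.*

**Corollary 1.7.** *(i) Let $X=X_s\to X_{s-1}\to\dots\to X_0=\operatorname{Spec}k$ be surjective morphisms of smooth projective varieties whose geometric generic fibers are as in Proposition 1.6. Then $X$ satisfies Beilinson's conjecture. For every model $\mathcal X$ of $X$ over $\mathbb F_q$ and every global field $K\supset\mathbb F_q$, the Albanese kernel of $\mathcal X_K$ is torsion and $CH_0(\mathcal X_K)$ has finite rank.*

*(ii) Let $p$ be odd, let $n\geq2$, and let $X$ be the double cover of $\mathbb P^n_k$ branched along any smooth hypersurface of degree $2n+2$. Then $CH_0(X_\Omega)=\mathbb Z$.*

Part (ii) depends on the arithmetic of $\Omega$. If Frobenius acts non-trivially on $H^n(X,\mathcal O_X)$, the method of Bloch and Srinivas [4] shows that over a sufficiently large field the zero-cycles of $X$ are not supported on any proper closed subset. For the geometry of varieties connected by chains of elliptic curves see [19].

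We do not prove the conjecture for all constant varieties. The method does not reach an arbitrary surface of general type, and we make no claim about non-constant varieties.

**Contents 1.8.** The second chapter recalls Soulé's weight argument and proves a moving lemma. The third establishes a rational equivalence on Drinfeld modular varieties which involves Frobenius and Hecke operators. Relations of this type are due to Anderson in rank one [2] and to Álvarez in every rank for the ring $\mathbb F_q[T]$ [1]. We need one over an arbitrary base curve, so we give a full proof. In the fourth chapter we transport the relation to elliptic surfaces and deduce Theorem 1.3. Theorem 1.5 is proved in the fifth chapter, and the examples are treated in the sixth.

## 2. Weights of zero-cycles

**Notation 2.1.** We use three standard facts about smooth projective varieties over $k$.

* A correspondence in $CH^{\dim Y}(X\times Y)\otimes\mathbb Q$ maps $T(X)$ into $T(Y)$, by the universal property of the Albanese variety.
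* We have $T(D)=0$ for a curve $D$.
* All points of $X(k)$ have the same class in $CH_0(X)\otimes\mathbb Q$, because any two lie on an irreducible curve and the $k$-points of a Jacobian are torsion.

For a scheme $V$ of finite type over $\mathbb F_q$ and an algebraically closed field $L\supset\mathbb F_q$, let $\Phi$ be the $L$-endomorphism of $V_L$ which raises the coordinates of a point to the $q$-th power. It acts on $CH_0(V_L)$ by push-forward and commutes with morphisms defined over $\mathbb F_q$.

Given $X$ over $k$, choose a model over some $\mathbb F_q$. We say that $z\in CH_0(X_\Omega)\otimes\mathbb Q$ *has weight* $w$ if $Q(\Phi)z=0$ for a non-zero $Q\in\mathbb Q[t]$ whose complex roots all have absolute value $q^{w/2}$. Replacing $\Phi$ and $q$ by their $m$-th powers does not change this condition, so it is independent of the model. The classes of weight $w$ form a subspace. A class which has two different weights is zero.

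**Lemma 2.2.** *Every element of $A_0(X)$ has weight one.*

*Proof.* Since $\Omega$ has transcendence degree one over $k$, every point of $X(\Omega)$ comes from a point of $D(\Omega)$ under a morphism $D\to X$ from a smooth projective curve over $k$. All $k$-points of $X$ have the same class, so $A_0(X)$ is spanned by the images of the spaces $A_0(D)$. On $A_0(D)=\operatorname{Jac}_D(\Omega)\otimes\mathbb Q$ the operator $\Phi$ is the Frobenius endomorphism of the Jacobian, and Weil's theorem applies. $\square$

**Lemma 2.3.** *For $z\in A_0(X)$ and $z'\in A_0(Y)$ we have $z\times z'=0$ in $A_0(X\times Y)$.*

*Proof.* This class has weight one by Lemma 2.2. It also has weight two, because $\Phi(z\times z')=\Phi z\times\Phi z'$. $\square$

**Lemma 2.4.** *Let $B$ be a smooth projective variety over $k$, let $U\subseteq B$ be a dense open subset, and let $j_1,\dots,j_m$ be non-constant regular functions on $U$. Then $CH_0(B_\Omega)$ is generated by the points $b\in U(\Omega)$ with $j_i(b)\notin k$ for all $i$.*

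*Proof.* Call such points good. We may assume $\dim B>0$. Given $b\in B(\Omega)$, choose an irreducible curve in $B_\Omega$ through $b$ which meets $U$ and on which no $j_i$ is constant. This is possible because any finite set of points lies on an irreducible curve. Let $D$ be its normalization.

The class of a point of $D$ over $b$ is a difference of two very ample classes. Choose finite maps $f_1,f_2:D\to\mathbb P^1$ whose fibers lie in these two classes. Let $K\subset\Omega$ be a finite extension of $k(\theta)$ over which $D$, the functions $f_1,f_2,j_i$, and the finitely many points of $D$ lying outside $U$ are defined.

A point of $D$ whose image is not good is either $K$-rational or a zero of some $j_i-c$ with $c\in k$. The degrees of such points over $K$ are therefore bounded. If $c\in\Omega$ has larger degree over $K$, all points of $f_1^{-1}(c)$ and $f_2^{-1}(c)$ have good image. The difference of these two fibers maps to the class of $b$. $\square$

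## 3. A Stickelberger relation

**Notation 3.1.** Let $C$ be a smooth, projective, geometrically connected curve over $\mathbb F_q$ with function field $F$ and a rational point $\infty$. Let $A$ be the ring of functions regular outside $\infty$, and let $\mathfrak n$ be a non-zero proper ideal of $A$. Fix $r\ge1$, put $V=(\mathfrak n^{-1}/A)^r$, and choose a non-zero $e\in V$. For an $\mathbb F_q$-algebra $R$ let $R\{\tau\}$ be the twisted polynomial ring with $\tau c=c^q\tau$.

Let $M$ be the moduli scheme of Drinfeld $A$-modules of rank $r$ and characteristic prime to $\mathfrak n$, with a full level $\mathfrak n$ structure. It is affine and smooth of pure dimension $r$ over $\mathbb F_q$ ([11]; [18], Chapter 1). We use the section indexed by $e$ to trivialize the underlying line bundle. An $R$-point of $M$ is then a pair $(\psi,\mu)$, where

* $\psi:A\to R\{\tau\}$ is a Drinfeld module such that $\psi_a$ has degree $r\deg a$ and invertible leading coefficient for $a\ne0$;
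* $\mu:V\to R$ is a level structure with $\mu(e)=1$.

An element $\gamma\in GL_r(A/\mathfrak n)$ sends $y=(\psi,\mu)$ to the point $y\gamma$ given by the isomorphism class of $(\psi,\mu\circ\gamma)$.

**Definition 3.2.** Let $L\supset\mathbb F_q$ be algebraically closed. Let $x=(\phi,\lambda)\in M(L)$ be a point whose characteristic map $\iota:A\to L$ is injective. Let $G\subset L$ be a finite $A$-submodule for $\phi$ with $G\cap\lambda(V)=0$. There is a unique separable $u_G\in L\{\tau\}$ with kernel $G$ and $u_G(\lambda(e))=1$. It is an isogeny from $\phi$ to a Drinfeld module $\phi^G$, and we write $x/G=(\phi^G,u_G\circ\lambda)$. Define zero-cycles on $M_L=M\times_{\mathbb F_q}\operatorname{Spec}L$ by
$$\mathsf T_j(x)=\sum_{|G|=q^j}[x/G],\qquad Z_n(x)=\sum_{\substack{i,j\ge0\\ i+j\le n}}\Phi^i\,\mathsf T_j(x).$$
Note that $M_L$ has dimension $r$: the characteristic map varies on it, and $\Phi$ changes it.

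**Theorem 3.3.** *For all sufficiently large $n$ and all $\gamma\in GL_r(A/\mathfrak n)$ we have $Z_n(x)=Z_n(x\gamma)$ in $CH_0(M_L)$.*

We will obtain all these cycles by pulling back one class on a vector bundle along different sections. From now on $\phi$ is fixed and $\lambda$ is any level structure on it, not necessarily with $\lambda(e)=1$. Definition 3.2 still makes sense, and the resulting cycles depend only on the isomorphism class $x$ of $(\phi,\lambda)$.

Let $\mathcal Z_\lambda$ be the affine $M_L$-scheme whose points in an $L$-algebra $R'$ are the triples $(\psi,\mu,u)$ with $(\psi,\mu)\in M(R')$, $u\in R'\{\tau\}$ and
$$\deg u\le n,\qquad u\phi_a=\psi_au\quad(a\in A),\qquad u\circ\lambda=\mu .$$

**Lemma 3.4.** *The scheme $\mathcal Z_\lambda$ is finite and reduced over $L$. The push-forward of its fundamental cycle to $M_L$ is $Z_n(x)$.*

*Proof.* At an $L$-point we have $u(\lambda(e))=1$. Hence $u=\tau^iu_G$, where $G$ is the set of roots of $u$. It is a finite $A$-submodule, it meets $\lambda(V)$ trivially because $\mu$ is injective, and $q^i|G|\le q^n$. Conversely each such pair $(i,G)$ gives exactly one point, and this point lies over $\Phi^i(x/G)$. It remains to show that the tangent spaces vanish.

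Consider a deformation $\psi+\epsilon\chi$, $u+\epsilon v$ over $L[\epsilon]/(\epsilon^2)$. Fix a non-constant $a\in A$. The constant term of $\psi_a$ is $c=\iota(a)^{q^i}$. Since $\tau\epsilon=0$, the isogeny condition gives
$$v\phi_a=\chi_au+cv. \tag{3.4.1}$$
Right multiplication by $\phi_a$ is a linear endomorphism of the left $L$-vector space $L\{\tau\}/L\{\tau\}u$. We claim that $c$ is not an eigenvalue.

The subspace $L\{\tau\}u_G/L\{\tau\}u$ is stable and has basis $\tau^lu_G$, $0\le l<i$. In this basis the endomorphism is triangular with diagonal entries $\iota(a)^{q^l}$. On the quotient $L\{\tau\}/L\{\tau\}u_G$ the eigenvalues are algebraic over $\mathbb F_q$, because a non-zero element of $\mathbb F_q[a]$ kills $G$. As $\iota(a)$ is transcendental over $\mathbb F_q$, the claim follows.

By (3.4.1) we now have $v=wu$ for some $w\in L\{\tau\}$, and then $\chi_a=w\psi_a-cw$. The inequality $\deg\chi_a\le\deg\psi_a$ forces $w\in L$. The normalization $(u+\epsilon v)(\lambda(e))=1$ gives $w=0$. So $u$ is not deformed, and hence neither are $\psi$ and $\mu$. $\square$

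**Notation 3.5.** We recall the elliptic sheaf of a Drinfeld module $\psi$ over $R$ ([12]; [5], Section 3). Make $P=R\{\tau\}$ into an $A\otimes R$-module by $(a\otimes c)\cdot m=cm\psi_a$. Let $\sigma$ be the endomorphism of $C_R$ induced by the $q$-th power map of $R$. There is an increasing chain $(\mathcal F_i)_{i\in\mathbb Z}$ of vector bundles of rank $r$ on $C_R$, all extending $P$ and compatible with base change, such that:

(a) $\mathcal F_{i+r}=\mathcal F_i(\infty)$, and $\mathcal F_{i+1}/\mathcal F_i$ is a line bundle on $\infty\times\operatorname{Spec}R$;

(b) $H^0(C_R,\mathcal F_i)$ consists of the elements of $P$ of degree at most $i$;

(c) left multiplication by $\tau$ extends to linear maps $\tau:\sigma^*\mathcal F_i\to\mathcal F_{i+1}$, which are injective on every fiber of $C_R\to\operatorname{Spec}R$.

*Proof of Theorem 3.3.* Write $M_L=\operatorname{Spec}R$. Let $(P,\mathcal F_i)$ be attached to $\phi$, regarded over $R$. Let $(P',\mathcal F'_i)$ be attached to the universal pair $(\psi,\mu)$. Define sheaves on $C_R$ by
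$$\mathcal H_n=\{\beta\in\mathcal Hom(\mathcal F'_0,\mathcal F_n):\ \beta(\mathcal F'_i)\subseteq\mathcal F_{i+n}\text{ for all }i\},$$
$$\mathcal H'_n=\{\beta\in\mathcal Hom(\sigma^*\mathcal F'_0,\mathcal F_{n+1}):\ \beta(\sigma^*\mathcal F'_i)\subseteq\mathcal F_{i+n+1}\text{ for all }i\}.$$
By (a), each of the chains involved is locally isomorphic to $\bigoplus_{l=0}^{r-1}\mathcal O(\lfloor (i+l)/r\rfloor\infty)$. Hence $\mathcal H_n$ and $\mathcal H'_n$ are vector bundles whose formation commutes with base change. On each fiber they have colength $r(r-1)/2$ in the ambient $\mathcal Hom$ sheaves. On each fiber we also have $\deg\sigma^*\mathcal F'_0=\deg\mathcal F'_0$ and $\deg\mathcal F_{n+1}=\deg\mathcal F_n+1$. Therefore
$$\deg\mathcal H'_n=\deg\mathcal H_n+r .$$

Increasing $n$ by $r$ twists both bundles by $\mathcal O(\infty)$. So for large $n$ the first cohomology of $\mathcal H_n(-\mathfrak n)$ and of $\mathcal H'_n(-\mathfrak n)$ vanishes. Fix such an $n$. Then
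$$H=H^0(C_R,\mathcal H_n(-\mathfrak n)),\qquad H'=H^0(C_R,\mathcal H'_n(-\mathfrak n))$$
are finitely generated projective $R$-modules which commute with base change, and $\operatorname{rk}H'=\operatorname{rk}H+r$ by Riemann–Roch. Let $\mathbf H$ and $\mathbf H'$ be their total spaces over $M_L$. The additive map
$$\delta(\beta)=\tau\circ\sigma^*\beta-\beta\circ\tau$$
sends sections of $\mathcal H_n$ to sections of $\mathcal H'_n$, and it defines an $M_L$-morphism $\delta:\mathbf H\to\mathbf H'$. None of these objects depends on $\lambda$.

*The morphism $\delta$ is finite.* We have $\delta(\beta)=\alpha(\sigma^*\beta)-\alpha'(\beta)$, where $\alpha:\sigma^*H\to H'$ and $\alpha':H\to H'$ are linear. By (c) the map $\alpha$ is injective on every fiber, so it has a linear retraction $\rho$. In local linear coordinates $\rho\circ\delta$ has the form
$$(z_l)_l\mapsto\Big(z_l^q-\sum_{l'} c_{ll'}z_{l'}\Big)_l .$$
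This map is finite, and hence so is $\delta$.

*The scheme $\mathcal Z_\lambda$ is the preimage of a section.* The maps $m\mapsto m\circ\lambda$ and $m\mapsto m\circ\mu$ identify both $P/\mathfrak nP$ and $P'/\mathfrak nP'$ with $\operatorname{Hom}_{\mathbb F_q}(V,R)$. Indeed they are surjective because Moore's determinant is invertible, and the ranks agree. The resulting isomorphism $P'/\mathfrak nP'\to P/\mathfrak nP$ is $A\otimes R$-linear and commutes with $\tau$. By the choice of $n$ it lifts to a section $\beta_\lambda$ of $\mathcal H_n$. Then
$$s_\lambda=-\delta(\beta_\lambda)$$
lies in $H'$, so it is a section of $\mathbf H'\to M_L$.

Translation by $\beta_\lambda$ identifies $\delta^{-1}(s_\lambda(M_L))$ with the scheme of sections $\beta$ of $\mathcal H_n$ such that $\delta(\beta)=0$ and $\beta\equiv\beta_\lambda\bmod\mathfrak n$. Over any $R$-algebra these conditions read as follows.

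* The equation $\delta(\beta)=0$ says that $\beta:P'\to P$ is right multiplication by $u=\beta(1)$.
* Right multiplication by $u$ is $A$-linear exactly when $u\phi_a=\psi_au$ for all $a$.
* It is then a section of $\mathcal H_n$ exactly when $\deg u\le n$. This follows from (a), (b) and the global generation of $\mathcal F'_i$ for large $i$.
* The congruence says that $u\circ\lambda=\mu$.

Thus $\delta^{-1}(s_\lambda(M_L))\cong\mathcal Z_\lambda$ over $M_L$.

*Conclusion.* Over each component of $M_L$ the dimension of $\mathbf H$ is $r+\operatorname{rk}H$, which is the rank of $\mathbf H'$. By Lemma 3.4 and [13], Theorem 6.2(a) and Proposition 7.1, we get
$$s_\lambda^*\,\delta_*[\mathbf H]=Z_n(x)\quad\text{in }CH_0(M_L).$$
Pull-back along any section of a vector bundle is the inverse of flat pull-back ([13], Corollary 6.5). So the left hand side is the same for $\lambda$ and for $\lambda\circ\gamma$. $\square$

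## 4. Non-constant elliptic curves

**Notation 4.1.** We keep Notation 3.1, with $r=2$. Let $E$ be a semi-stable elliptic curve over $F$ with conductor $\mathfrak n\infty$ and split multiplicative reduction at $\infty$. Since $\mathfrak n\ne A$, it has at least two bad places. Write
$$L_{\mathfrak n}(E,t)=\prod_{v\nmid\mathfrak n\infty}\big(1-a_vt^{\deg v}+q^{\deg v}t^{2\deg v}\big)^{-1}=\sum_{j\ge0}c_jt^j,$$
where $a_v$ is the trace of Frobenius at $v$. By the theorems of Grothendieck and Deligne [9], the complete $L$-function of $E$ is a polynomial whose inverse roots have absolute value $q$. We obtain $L_{\mathfrak n}(E,t)$ from it by multiplying by a factor $1\pm t^{\deg v}$ for each bad place. So $L_{\mathfrak n}(E,t)$ is a polynomial whose inverse roots have absolute value $q$ or $1$.

Let $M_F$ be the generic fiber of $M\to\operatorname{Spec}A$, let $\overline M$ be its smooth compactification, and put $J=\operatorname{Pic}^0(\overline M)$. The geometric points of $J$ are the classes of divisors of degree zero on every geometric component. The correspondences $\mathsf T_j$ and the group $GL_2(A/\mathfrak n)$ act on $J$, and these two actions commute.

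We need the modularity theorem in the following form.

**Proposition 4.2.** *There are an $F$-homomorphism $h:J\to E$ and an element $\gamma\in GL_2(A/\mathfrak n)$ such that $h\circ\mathsf T_j=c_jh$ for all $j$, and $h\circ\gamma\ne h$.*

*Proof.* We recall the standard argument; see Section 8 of [14] and Theorem 7.8 of [21]. By [8] there is a cuspidal automorphic representation $\Pi$ of $GL_2$ over $F$ with trivial central character, conductor $\mathfrak n\infty$, Steinberg component at $\infty$, and Hecke eigenvalues $a_v$. In particular it is self-dual.

Let $\ell\neq p$ be a prime. Drinfeld's reciprocity law [11] and the isogeny theorem of Zarhin and Mori (see [24], Chapter XII) identify $\operatorname{Hom}_F(J,E)\otimes\overline{\mathbb Q}_\ell$ with the space of vectors in $\bigotimes'_{v\ne\infty}\Pi_v$ fixed by the principal congruence subgroup of level $\mathfrak n$. This identification respects the Hecke operators and the action of $GL_2(A/\mathfrak n)$.

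The series $\sum\mathsf T_jt^j$ is the standard Euler product of the Hecke operators outside $\mathfrak n\infty$, so $\mathsf T_j$ acts on this space as $c_j$. The space is non-zero, because the conductor of $\Pi$ away from $\infty$ is $\mathfrak n$. It has no non-zero vector fixed by $GL_2(A/\mathfrak n)$, because $\mathfrak n\ne A$. So any $h\ne0$ will do. $\square$

**Proposition 4.3.** *Let $S$ be a smooth projective surface over $\mathbb F_q$ with a morphism to $C$ whose generic fiber is $E$. Then $T(S_k)=0$.*

*Proof.* Take $h$ and $\gamma$ as above. Choose an $F$-rational divisor on $\overline M$ which has the same degree $d>0$ on every geometric component. For a geometric point $y$ let $D_y$ be the part of this divisor on the component of $y$. Define $F$-morphisms $f,f':\overline M\to E$ by
$$f(y)=h(d[y]-D_y),\qquad f'(y)=f(y)-f(y\gamma).$$
The map $f'$ induces the non-zero homomorphism $h'=d(h-h\circ\gamma)$ on $J$, and $h'\circ\mathsf T_j=c_jh'$.

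Let $L$ be an algebraic closure of the function field of $S_k$, let $\overline F\subset L$ be the algebraic closure of $F$, and let $s\in E(L)\subset S(L)$ be the tautological point. Since $f'$ is non-constant on some geometric component, there is an $x\in\overline M(L)$ with $f'(x)=s$. This point is not defined over $\overline F$, so it is not a cusp. The morphism
$$y\mapsto\sum_{|G|=q^j}f'(y/G)-c_jf'(y)$$
induces zero on $J$, so it is constant on every geometric component. Hence in the group $E(L)$ we have
$$\sum_{|G|=q^j}f'(x/G)\equiv c_js\pmod{E(\overline F)}. \tag{4.3.1}$$

Let $I\subset CH_0(S_L)$ be the subgroup generated by the points $\operatorname{Spec}L\to S$ whose image is not the generic point of $S$. It is stable under $\Phi$ and contains the classes of the points of $E(\overline F)$. By Abel's theorem on the curve $E_L\subset S_L$, the map $P\mapsto[P]$ is a homomorphism
$$E(L)/E(\overline F)\to CH_0(S_L)/I. \tag{4.3.2}$$

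The map $f$ spreads out to an $\mathbb F_q$-morphism $M^\circ\to S$, where $M^\circ\subset M$ is the preimage of a dense open subset of $C$. Extend it to $f:M'\to S$, where $M'$ is a compactification of $M^\circ$ over $\mathbb F_q$. The cycle $Z_n(x)-Z_n(x\gamma)$ is supported on $M^\circ_L$. For large $n$, Theorem 3.3 and the localization sequence show that on $M'_L$ it is rationally equivalent to a cycle supported on $(M'\setminus M^\circ)_L$. Since $M'\setminus M^\circ$ has dimension at most one, its image under $f_*$ lies in $I$.

Now $f_*$ commutes with $\Phi$, and $\mathsf T_j(x\gamma)=\mathsf T_j(x)\gamma$. So (4.3.1) and (4.3.2) give
$$\sum_{i+j\le n}c_j\Phi^i[s]\in I$$
for all large $n$. Subtracting the same relation for $n-1$, we find that for large $n$
$$Q(\Phi)[s]\in I,\qquad\text{where } Q(t)=t^nL_{\mathfrak n}(E,1/t).$$

We finish as in [4]. The class $Q(\Phi)[s]$ is supported on $D_L$ for some closed subset $D\subset S_k$ of pure dimension one. Take the norm down to the function field of $S_k$ and spread out. This shows that the correspondence $Q(\Phi)\in CH^2(S_k\times S_k)\otimes\mathbb Q$ equals $\Gamma_1+\Gamma_2$, where $\Gamma_1$ does not dominate the first factor and $\Gamma_2$ is supported on $S_k\times D$.

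The correspondence $\Gamma_1$ kills all zero-cycles. The correspondence $\Gamma_2$ factors through the normalization of $D$, so it kills $T(S_k)$. Thus $Q(\Phi)T(S_k)=0$. The roots of $Q$ have absolute value $0$, $1$ or $q$, while every element of $T(S_k)$ has weight one by Lemma 2.2. Hence $T(S_k)=0$. $\square$

*Proof of Theorem 1.3.* Choose a global field $F\subset\Omega$ with constant field $\mathbb F_q$ such that $X$ is defined over $\mathbb F_q$, and $E$ and $g$ are defined over $F$. The function $j(E)$ has a pole. After enlarging $F$ we may assume that it has at least two poles, that $E$ is semi-stable, and that $E$ has split multiplicative reduction at a place $\infty$ of degree one. We are then in the situation of Notation 4.1.

Let $S\to C$ be a smooth projective model of $E$. The map $g$ defines a rational map from $S$ to the model of $X$. After blowing up closed points of $S$ we may assume that it is a morphism. The curve $E_\Omega$ is a fiber of $S_\Omega\to C_\Omega$, and $g$ is the restriction of $S_\Omega\to X_\Omega$ to it.

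Every homomorphism from $E_\Omega$ to $\operatorname{Alb}_{S_k}\times_k\operatorname{Spec}\Omega$ is zero. Otherwise $E_\Omega$ would be isogenous to a curve defined over $k$, and $j(E)$ would lie in $k$. So for $P,P'\in E(\Omega)$ the class $[P]-[P']\in CH_0(S_\Omega)$ has trivial Albanese image. It is torsion by Proposition 4.3, and hence zero by [20]. Its image in $CH_0(X_\Omega)$ is $[g(P)]-[g(P')]$. $\square$

## 5. The fibration theorem

*Proof of Theorem 1.5.* Choose a closed point of the generic fiber of $\pi$, say of degree $d$. Let $\Gamma\in CH^{\dim X}(Y\times X)\otimes\mathbb Q$ be $1/d$ times the class of its closure. Then $\pi_*\Gamma_*$ is the identity, so $\pi_*:T(X)\to T(Y)$ is surjective. We will show that $\Gamma_*\pi_*$ is the identity on $T(X)$.

Let $L$ be an algebraic closure of $k(X)$ and let $\xi\in X(L)$ be the tautological point. The fiber $W\subset X_L$ over $\pi(\xi)$ is a base change of the geometric generic fiber of $\pi$. Both $[\xi]$ and $\Gamma_*[\pi(\xi)]$ come from cycles of degree one on $W$. By hypothesis there is an equality
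$$[\xi]-\Gamma_*[\pi(\xi)]=\sum_i r_i\big([g_i(P_i)]-[g_i(Q_i)]\big)$$
in $CH_0(X_L)\otimes\mathbb Q$. Here $r_i\in\mathbb Q$, the $g_i:D_i\to X_L$ are morphisms from elementary curves, and $P_i,Q_i\in D_i(L)$. Each $D_i$ is either the base change of a curve $D_i^0$ over $k$, or an elliptic curve whose invariant $j_i$ is not in $k$.

These data and this equality are defined over a finite extension of $k(X)$. By de Jong's theorem [7] we may take this extension to be the function field of a smooth projective variety $B$ with a generically finite surjective morphism $\rho:B\to X$. Over a small enough dense open $U\subseteq B$ we obtain smooth projective families of curves $\mathcal D_i\to U$, sections $P_i,Q_i$, and morphisms $g_i:\mathcal D_i\to X$. In the first case $\mathcal D_i=U\times D_i^0$. In the second case $j_i$ is a non-constant regular function on $U$.

After shrinking $U$, the equality holds between correspondences on $U\times X$. Restricting it to a point $b\in U(\Omega)$ gives
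$$(1-\Gamma_*\pi_*)[\rho(b)]=\sum_ir_i\big([g_i(P_i(b))]-[g_i(Q_i(b))]\big) \tag{5.1}$$
in $CH_0(X_\Omega)\otimes\mathbb Q$.

Let $z\in T(X)$. Then $z'=\rho^*z/\deg\rho$ lies in $T(B)$, and $\rho_*z'=z$. By Lemma 2.4 we can write $z'=\sum_bn_b[b]$, where each $b$ lies in $U(\Omega)$ and none of the values $j_i(b)$ lies in $k$. Multiply (5.1) by $n_b$ and sum over $b$. The left hand side becomes $z-\Gamma_*\pi_*z$. On the right hand side the terms of the second kind vanish by Theorem 1.3.

Consider a term of the first kind. Regard $P_i$ and $Q_i$ as maps $U\to D^0_i$. The closures of the graphs of $P_i$ and $Q_i$ are correspondences from $B$ to $D_i^0$, and the closure of the graph of $g_i$ is a correspondence from $B\times D_i^0$ to $X$. Fix $b_0\in B(k)$. By Lemma 2.3,
$$[b]\times\big([P_i(b)]-[Q_i(b)]\big)=[b_0]\times\big([P_i(b)]-[Q_i(b)]\big).$$
So the term contributes
$$r_i\,g_{i*}\big([b_0]\times(P_{i*}z'-Q_{i*}z')\big).$$
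Both $P_{i*}z'$ and $Q_{i*}z'$ lie in $T(D^0_i)=0$. Hence $z=\Gamma_*\pi_*z$. The last assertion of the theorem is the case $Y=\operatorname{Spec}k$. $\square$

## 6. Varieties with elementary zero-cycles

*Proof of Proposition 1.6.* Each of the four classes is stable under extension of the algebraically closed base field. So it is enough to verify the condition of Definition 1.4 for $L'=L$.

(i) Smooth projective curves of genus at most one are elementary.

(ii) We check the hypothesis of (i). First let the base field be algebraically closed of characteristic zero. By the theorem of Bogomolov–Mumford and Mori–Mukai, a projective K3 surface has an ample divisor whose components are rational, and it is the image of a smooth projective elliptic surface ([16], Chapter 13, Sections 1 and 2). The divisor is connected and meets the image of every fiber. So any two points are joined by a chain of curves of geometric genus at most one.

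A K3 surface over $L$ lifts to a smooth projective scheme over a complete discrete valuation ring of characteristic zero with residue field $L$ [10]. Lift two given points and join the lifts by such a chain, after a finite extension of the ring. The specialization of the chain is connected. By semi-stable reduction its components again have geometric genus at most one.

(iii) The lines used below for $N=2$ are known to sweep out double covers by elliptic curves; see [23]. We give an argument which is valid for every $f$ and every $p$.

Let $\varpi:W\to\mathbb P^n$ be the cover. It is finite and flat of degree $N$. If $w$ vanishes at $z\in W(L)$, then $N[z]=\varpi^*[\varpi(z)]$. So all such points have the same class in $CH_0(W)\otimes\mathbb Q$. It therefore suffices to join any point $x$ with $w(x)\ne0$ to one of them by the image of an elementary curve.

Choose coordinates and rescale $w$ so that $\varpi(x)=(1:0:\dots:0)$ and $f(s,v)$ is monic of degree $Nm$ in $s$, where $v=(v_1,\dots,v_n)$. We look for a non-zero $v\in L^n$ and a factorization
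$$f(s,v)=a(s)^Nb(s) \tag{6.1}$$
of the following shape:

* if $N=2$, then $a$ is monic of degree $m-2$ and $b$ is monic of degree $4$;
* if $N\ge3$, then $a$ is monic of degree $m-1$ and $b=(s-\alpha_1)^{N-2}(s-\alpha_2)(s-\alpha_3)$.

The unknowns are $v$, the lower coefficients of $a$, and either the lower coefficients of $b$ or the $\alpha_i$. In both cases (6.1) consists of $Nm$ equations in $n+m+2$ unknowns, and $n+m+2>Nm$ by hypothesis. The origin is a solution, so by Krull's theorem there is another one. If $v=0$, then (6.1) reads $s^{Nm}=a^Nb$, which forces all unknowns to vanish. Hence there is a solution with $v\neq0$.

Let $\Lambda$ be the line through $\varpi(x)$ and $(0:v)$. Let $D$ be an irreducible component of $\varpi^{-1}(\Lambda)$ through $x$, with its reduced structure. By flatness $D$ maps onto $\Lambda$, so it contains a point with $w=0$. It is birational to a component of the curve $y^N=b(s)$.

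For $N=2$ such a component has geometric genus at most one. For $N\geq3$ the homogeneous equation is $y^N=l_1^{N-2}l_2l_3$ with non-zero linear forms $l_i$ on $\Lambda$. After changing coordinates on $\Lambda$ and rescaling $y$, the $l_i$ have coefficients in $\{0,1\}$, so every component is defined over $k$. In both cases the normalization of $D$ is elementary.

(iv) On a product we write
$$[(x,y)]-[(x',y')]=([x]-[x'])\times[y]+[x']\times([y]-[y']).$$
For a surjective morphism we lift points and compose the maps from elementary curves with it. $\square$

*Proof of Corollary 1.7.* (i) Theorem 1.5 and Proposition 1.6 give $T(X_s)\cong\dots\cong T(X_0)=0$. Embed $K$ in $\Omega$ over $\mathbb F_q$. The kernel of $CH_0(\mathcal X_K)\to CH_0(X_\Omega)$ is torsion by a norm argument, so the Albanese kernel of $\mathcal X_K$ is torsion. The group $\operatorname{Alb}_{\mathcal X}(K)$ is finitely generated by the Mordell–Weil theorem. Hence $CH_0(\mathcal X_K)$ has finite rank.

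(ii) Take $N=2$ and $m=n+1$ in Proposition 1.6(iii). The direct image of $\mathcal O_X$ on $\mathbb P^n$ is $\mathcal O\oplus\mathcal O(-n-1)$. So $H^1(X,\mathcal O_X)=0$ and the Albanese variety of $X$ is trivial. By (i) and [20], every zero-cycle of degree zero on $X_\Omega$ is rationally equivalent to zero. $\square$
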